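\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}

\begin{document}

\title[]{Maximal abelian extensions of global function fields are not large}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the maximal abelian extension of a global function field is not large. This settles, for every global field of positive characteristic, a question which is open for the rational numbers. For function fields of characteristic $p$ in at least two variables, we prove the same for the maximal nilpotent extension and for the maximal Galois extension of degree prime to $p$. As an application, for every $d$ we obtain an infinite non-large field without proper extensions of degree at most $d$. The proofs use explicit forms of the additive group, together with an average over Frobenius orbits of characters.
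\end{abstract}

\maketitle

\section{Introduction}

A field $\Omega$ is \emph{large} (or \emph{ample}) if every smooth geometrically integral curve over $\Omega$ that has a rational point has infinitely many. A well-known question in field arithmetic asks whether $\Q^{ab}$, the maximal abelian extension of $\Q$, is large; see the survey \cite{BSF}. By a theorem of Pop \cite{Pop96}, a positive answer would imply Shafarevich's conjecture that the absolute Galois group of $\Q^{ab}$ is free. By a theorem of Fehm and Petersen \cite{FP}, it would also imply that non-zero abelian varieties over $\Q^{ab}$ have infinite rank, as asked by Frey and Jarden \cite{FreyJarden}.

The question makes sense for any global field $K$ and, to our knowledge, it had not been answered for any of them. For global function fields the analogue of Shafarevich's conjecture is a theorem of Harbater \cite{Harbater} and Pop \cite{Pop95}, but their proofs do not decide whether $K^{ab}$ is large. The usual way to show that a field is not large is to apply a finiteness theorem for rational points, and such theorems give no control over all the abelian extensions of $K$ at once.

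Our first result answers the question in positive characteristic. By a \emph{function field} we mean a finitely generated transcendental extension of an arbitrary field.

\begin{theorem}\label{ThmAbIntro}
Let $K$ be a function field of characteristic $p>0$, for instance a global function field. Then $K^{ab}$ is not large. More precisely, there is $t\in K$ such that for every sufficiently large power $q$ of $p$, the only $K^{ab}$-rational point of the smooth affine curve
\begin{equation}\label{EqnC}
C_q:\quad y^q=x+t^2x^q+tx^{pq}
\end{equation}
is $(0,0)$. When $K=k(t)$, this holds for every power $q\ge 3$ of $p$.
\end{theorem}

For example, the curve $y^3=x+t^2x^3+tx^9$ has exactly one point over $\F_3(t)^{ab}$.

If the field of constants is imperfect, we can treat towers of unbounded length. Let $K^{nil}$ be the compositum of all finite Galois extensions of $K$ with nilpotent Galois group, and let $K^{(p')}$ be the compositum of all finite Galois extensions of $K$ of degree prime to $p$.

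\begin{theorem}\label{ThmNilIntro}
Let $k$ be an imperfect field of characteristic $p$ and let $K$ be a finite extension of $k(t)$. Then neither $K^{nil}$ nor $K^{(p')}$ is large. More precisely, if $s\in k$ is not a $p$-th power and $q>[K:k(t)]$ is a power of $p$, then over both fields the only rational point of the smooth affine curve
\begin{equation}\label{EqnD}
D_q:\quad y^{q^2}=x+tx^q+s^qx^{q^2}
\end{equation}
is $(0,0)$.
\end{theorem}

This applies to all function fields of characteristic $p$ in two or more variables. It is essential that $K^{(p')}$ is built from \emph{Galois} extensions of degree prime to $p$. Indeed, by results of Colliot-Th\'el\`ene \cite{CT} and Jarden \cite{Jarden}, the fixed field of a Sylow $p$-subgroup of the absolute Galois group of $K$ is large.

Theorems \ref{ThmAbIntro} and \ref{ThmNilIntro} are deduced in Section \ref{SecProofs} from Theorems \ref{ThmMainAb} and \ref{ThmMainTame}. The curves $C_q$ and $D_q$ are forms of the additive group, of the kind classified by Russell \cite{Russell}. The closest earlier results are due to Oesterl\'e \cite{Oesterle} and Voloch \cite{Voloch}, who proved finiteness of rational points over a fixed global function field for wound unipotent groups of dimension less than $p-1$ and for curves that change genus, respectively. The idea of bounding the poles of a solution by exploiting inseparability comes from that theory. Imperfect fields were also used by Hrushovski to construct a non-PAC field whose perfect closure is PAC, see \cite[Section 11.7]{FJ}. In characteristic $0$, Pirola's theorem \cite{Pirola} on hyperelliptic curves in generic abelian varieties controls points over the multiquadratic extensions of $\C(t)$.

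A bound for the poles is not enough for Theorem \ref{ThmAbIntro}, because a small pole can occur at each ramified place and the number of these places is unbounded. We decompose the $x$-coordinate of a point according to the characters of the Galois group. The shape of \eqref{EqnC} forces the characters that occur to form complete orbits under $\chi\mapsto\chi^p$, and along such an orbit every small pole is compensated by a zero at the same place. This contradicts the product formula. For Theorem \ref{ThmNilIntro} the mechanism is different: a pole forces an inseparable extension of the residue field.

Let us now state two applications. The first one concerns finitely generated fields.

\begin{corollary}[cf.\ Sec.\ \ref{SecFG}]\label{CoroFG}
Let $K$ be an infinite finitely generated field of positive characteristic. No finite extension of $K^{ab}$ is large. If $K$ is not a global field, then no finite extension of $K^{nil}$ is large.
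\end{corollary}

The second one is related to Koenigsmann's conjecture that an infinite field with finitely generated absolute Galois group is large \cite{JK, BSF}; see \cite{CFTY, Johnson} for recent work on Galois groups and largeness. We show that the absence of extensions up to any fixed degree does not imply largeness.

\begin{corollary}[cf.\ Sec.\ \ref{SecSmall}]\label{CoroSmall}
For every prime $p$ there is an infinite non-large field $\Omega$ of characteristic $p$ which has no proper extension of degree less than $p$, and in which every element is an $n$-th power for all $n$ prime to $p$. In particular, there are quadratically closed fields that are not large.
\end{corollary}

Our arguments depend on the fields being imperfect. They do not decide whether $\Q^{ab}$ is large, and they do not settle Koenigsmann's conjecture; see Section \ref{SecScope}.

\section{Review of valuations}

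In this section we fix notation and recall the standard facts about valuations that we need. See \cite{Serre, Stichtenoth} for proofs. From now on all fields have characteristic $p>0$, and $E^q$ denotes the subfield of $q$-th powers of a field $E$.

\subsection{Ramification}
Given a finite extension $L/E$ and a discrete valuation $w$ on $L$, we write $e_w(L/E)$ for the ramification index and $f_w(L/E)$ for the degree of the residue field extension. Both are multiplicative in towers.

\begin{lemma}\label{LemmaEF}
We have $e_w(L/E)f_w(L/E)\le [L:E]$. If $L/E$ is Galois, then $e_w(L/E)f_w(L/E)$ divides $[L:E]$.
\end{lemma}

No separability of the residue field extension is assumed here; see \cite[Ch.\ I, \S4 and \S7]{Serre}.

\subsection{Function fields in one variable}
Let $F$ be a function field in one variable over a field $k$. A \emph{place} of $F$ is a surjective valuation $v:F^\times\to\Z$ which is trivial on $k$, and $\deg v$ is the degree of its residue field over $k$.

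\begin{lemma}[Product formula]\label{LemmaProduct}
For $z\in F^\times$ we have $v(z)=0$ for all but finitely many places $v$, and
$$
\sum_v v(z)\deg v=0.
$$
\end{lemma}

Suppose that $k$ is algebraically closed. Then all places have degree $1$, and $F\ne F^p$. Each $t\in F-F^p$ is a separating variable, so that the derivation $d/dt$ is defined on every separable algebraic extension of $F$. If $\pi$ is a uniformizer at a place $v$, we put $v(dt)=v(dt/d\pi)$. This integer does not depend on $\pi$, and it is $0$ for all but finitely many $v$.

\section{Preliminary lemmas on additive curves}

\subsection{Additive curves}
By an \emph{additive curve} over a field $E$ we mean an affine plane curve
$$
U:\quad y^Q=x+a_1x^p+\cdots+a_rx^{p^r}
$$
with $a_1,\dots,a_r\in E$ and $Q$ a power of $p$. The curves $C_q$ and $D_q$ are of this form. For every extension $L/E$, the set $U(L)$ is an $\F_p$-vector subspace of $L\times L$. We write $U(L)=0$ when $(0,0)$ is its only element.

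\begin{lemma}\label{LemmaNotLarge}
An additive curve $U$ over $E$ is smooth and geometrically integral. In particular, if $U(E)=0$ then $E$ is not large.
\end{lemma}

\begin{proof}
The derivative of the right hand side with respect to $x$ is $1$, so $U$ is smooth. Over an algebraic closure of $E$, the projection to the $x$-line is finite and bijective, so $U$ is geometrically irreducible. The last assertion follows from the definition of a large field.
\end{proof}

\subsection{Extensions with pro-$p$ Galois group}
The next lemma will allow us to ignore wild ramification.

\begin{lemma}\label{LemmaProP}
Let $U$ be an additive curve over $E$ and let $E'/E$ be a Galois extension whose Galois group is pro-$p$. If $U(E)=0$, then $U(E')=0$.
\end{lemma}

\begin{proof}
Suppose that $P\in U(E')$ is non-zero, and let $L/E$ be a finite Galois subextension over which $P$ is defined. The conjugates of $P$ span a non-zero finite $\F_p$-vector space $W\subseteq U(L)$, on which the $p$-group $\Gal(L/E)$ acts. The number of fixed points is congruent to $\#W$ modulo $p$, hence it is divisible by $p$. As $0$ is fixed, there is a non-zero fixed point. This point belongs to $U(E)$, a contradiction.
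\end{proof}

\subsection{Derivatives in tame extensions}

\begin{lemma}\label{LemmaDerivative}
Let $F$ be a function field in one variable over an algebraically closed field $k$, let $t\in F-F^p$, and let $L/F$ be a finite Galois extension of degree prime to $p$. Let $v$ be a place of $F$ and let $w:L^\times\to\Q$ be a valuation that restricts to $v$. For all $z\in L^\times$ we have
$$
w\left(\frac{dz}{dt}\right)\ge w(z)-v(dt)-1.
$$
\end{lemma}

\begin{proof}
Let $\pi\in F$ be a uniformizer at $v$. By Lemma \ref{LemmaEF}, the index $e=e_w(L/F)$ is prime to $p$. Since $k$ is algebraically closed, the completion of $L$ at $w$ is $k((\pi^{1/e}))$. The derivation $\pi\, d/d\pi$ acts on this field term by term, multiplying $\pi^{j/e}$ by $j/e\in\F_p$. Hence $w(\pi\, dz/d\pi)\ge w(z)$. The result follows on dividing by $\pi\, dt/d\pi$, which has valuation $v(dt)+1$.
\end{proof}

\section{Points over abelian extensions}

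\subsection{Main result for abelian extensions}
Throughout this section, $F$ is a function field in one variable over an algebraically closed field $k$, and $t\in F-F^p$. A place $v$ of $F$ is \emph{finite} if $v(t)\ge 0$, and \emph{infinite} otherwise. As $t\notin k$, there is at least one infinite place. Let $B$ be a positive integer such that
\begin{equation}\label{EqnB}
v(dt)+1\le B\ \mbox{ for all finite }v,\qquad -v(t)\le B\ \mbox{ for all infinite }v.
\end{equation}
Such an integer always exists, and for $F=k(t)$ we can take $B=1$. Our goal is the following.

\begin{theorem}\label{ThmMainAb}
Let $q\ge 2B+1$ be a power of $p$. Then $C_q(F^{ab})=0$.
\end{theorem}

In the lemmas below we fix such a $q$, and a finite abelian extension $L/F$ of degree $m$ prime to $p$. We write $G=\Gal(L/F)$. For each place $v$ of $F$ we choose a valuation $w_v:L^\times\to\Q$ that restricts to $v$. By Lemma \ref{LemmaEF}, it takes values in $\frac{1}{m}\Z$.

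\subsection{Bounds for the poles}

\begin{lemma}\label{LemmaPoles}
Let $(x,y)\in C_q(L)$ with $x\ne 0$, and let $v$ be a place of $F$.
\begin{itemize}
\item[(i)] If $v$ is finite, then $w_v(x)\ge -1/(2p)$.
\item[(ii)] If $v$ is infinite, then $w_v(x)>0$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $w=w_v$. For (i) we may assume that $w(x)<0$. Differentiating \eqref{EqnC} gives
$$
\frac{dx}{dt}=-2tx^q-x^{pq}.
$$
Since $w(t)\ge 0$ and $w(x)<0$, the right hand side has valuation exactly $pq\cdot w(x)$. By Lemma \ref{LemmaDerivative} and \eqref{EqnB} we get $pq\cdot w(x)\ge w(x)-B$. As $pq-1\ge 2pB$, this gives
$$
w(x)\ge -\frac{B}{pq-1}\ge -\frac{1}{2p}.
$$

For (ii), let $e=-v(t)$, so that $0<e<2e<q$. Consider the three terms on the right hand side of
$$
x=y^q-t^2x^q-tx^{pq}.
$$
Their valuations are congruent to $0$, $-2e$ and $-e$ modulo $\frac{q}{m}\Z$, where the first term is omitted if $y=0$. These classes are distinct, because $m$ is prime to $q$ and $q$ divides neither $e$ nor $2e$. Hence $w(x)$ is the minimum of the valuations of the terms. In particular $w(x)\le q\cdot w(x)-2e$, that is, $w(x)\ge 2e/(q-1)>0$.
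\end{proof}

\subsection{Decomposition by characters}
Let $\widehat{G}=\Hom(G,k^\times)$. For $z\in L$ and $\chi\in\widehat{G}$ we define
\begin{equation}\label{EqnProj}
z_\chi=\frac{1}{m}\sum_{\sigma\in G}\chi(\sigma)^{-1}\sigma(z).
\end{equation}
Then $z=\sum_\chi z_\chi$ is the decomposition of $z$ in the direct sum $L=\bigoplus_\chi L_\chi$, where
$$
L_\chi=\{u\in L:\sigma(u)=\chi(\sigma)u\mbox{ for all }\sigma\in G\}.
$$
Each $L_\chi$ is an $F$-vector space, and the $p$-th power of an element of $L_\chi$ belongs to $L_{\chi^p}$. Since $\chi\mapsto\chi^p$ is a permutation of $\widehat{G}$, we obtain
\begin{equation}\label{EqnFrob}
(z^p)_{\chi^p}=(z_\chi)^p.
\end{equation}

\begin{lemma}\label{LemmaSupport}
Let $(x,y)\in C_q(L)$ and let $S=\{\chi\in\widehat{G}:x_\chi\ne 0\}$. If $\chi\in S$, then $\chi^p\in S$.
\end{lemma}

\begin{proof}
Since $L/F$ is separable, $t\notin L^p$. Thus $t$ has degree $q\ge 3$ over $L^q$, and $1,t,t^2$ are linearly independent over $L^q$.

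Let $\chi\in\widehat{G}$. Taking the $\chi^{pq}$-component of \eqref{EqnC} and using \eqref{EqnFrob}, we find
$$
x_{\chi^{pq}}=(y_{\chi^p})^q-t^2(x_{\chi^p})^q-t(x_\chi)^{pq}.
$$
By linear independence, the right hand side is non-zero as soon as $x_\chi\ne 0$ or $x_{\chi^p}\ne 0$. Since every character is a $p$-th power, it follows that both maps $\psi\mapsto\psi^{pq}$ and $\psi\mapsto\psi^q$ send $S$ into $S$. They are injective and $S$ is finite, so they permute $S$. The map $\psi\mapsto\psi^p$ is the composition of the first one with the inverse of the second one, so it also permutes $S$.
\end{proof}

\subsection{A numerical lemma}

\begin{lemma}\label{LemmaNumerical}
Let $f$ be a positive integer and let $a_i$, for $i\in\Z/f\Z$, be real numbers such that
$$
a_i\ge-\frac{1}{2p}\qquad\mbox{and}\qquad a_{i+1}-pa_i\in\Z
$$
for all $i$. Then $\sum_i a_i\ge 0$.
\end{lemma}

\begin{proof}
Write $a^+=\max\{a,0\}$ and $a^-=\max\{-a,0\}$. We claim that for all $i$
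$$
p\,a_i^-\le |a_{i+1}|=a_{i+1}^++a_{i+1}^-.
$$
This is clear if $a_i\ge 0$. Otherwise $|pa_i|\le 1/2$, so no element of $pa_i+\Z$ has absolute value less than $|pa_i|$, and the claim follows. Adding over $i$ we get
$$
\sum_i a_i^+\ge (p-1)\sum_i a_i^-\ge\sum_i a_i^-,
$$
as required.
\end{proof}

\subsection{Proof of Theorem \ref{ThmMainAb}}
Let $E$ be the compositum of all finite abelian extensions of $F$ of degree prime to $p$. The extension $F^{ab}/E$ is Galois with pro-$p$ Galois group. By Lemma \ref{LemmaProP}, it suffices to show that $C_q(L)=0$ for every $L$ as above.

Suppose that $(x,y)\in C_q(L)$ is non-zero. Then $x\ne 0$ by \eqref{EqnC}, so there is $\chi\in\widehat{G}$ with $x_\chi\ne 0$. Choose $f\ge 1$ with $\chi^{p^f}=\chi$, and define
$$
u_i=x_{\chi^{p^i}},\qquad i\in\Z/f\Z.
$$
By Lemma \ref{LemmaSupport}, all the $u_i$ are non-zero. The elements $u_i^m$ and $u_{i+1}/u_i^p$ are fixed by $G$, so they belong to $F^\times$. Applying Lemma \ref{LemmaProduct} to $u_i^m$ we get
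\begin{equation}\label{EqnSumZero}
\sum_v w_v(u_i)=0\qquad\mbox{for all }i,
\end{equation}
where only finitely many terms are non-zero. From $u_{i+1}/u_i^p\in F^\times$ we get
\begin{equation}\label{EqnCongr}
w_v(u_{i+1})-p\cdot w_v(u_i)\in\Z\qquad\mbox{for all }i\mbox{ and }v.
\end{equation}

For each $\sigma\in G$ the point $(\sigma(x),\sigma(y))$ belongs to $C_q(L)$, so Lemma \ref{LemmaPoles} applies to $\sigma(x)$. By \eqref{EqnProj}, each $u_i$ is a $k$-linear combination of the $\sigma(x)$. Therefore
$$
w_v(u_i)\ge-\frac{1}{2p}\ \mbox{ for finite }v,\qquad w_v(u_i)>0\ \mbox{ for infinite }v.
$$
If $v$ is finite, then \eqref{EqnCongr} and Lemma \ref{LemmaNumerical} give $\sum_i w_v(u_i)\ge 0$. If $v$ is infinite, then $\sum_i w_v(u_i)>0$. Since there is at least one infinite place, we conclude that
$$
\sum_{i\in\Z/f\Z}\ \sum_v w_v(u_i)>0.
$$
This contradicts \eqref{EqnSumZero}, and Theorem \ref{ThmMainAb} is proved. \qed

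\section{Points over Galois extensions of degree prime to $p$}

\subsection{Main result for extensions of degree prime to $p$}
In this section $k$ is an imperfect field, $s\in k-k^p$, and $K$ is a finite extension of $k(t)$, not necessarily separable.

\begin{theorem}\label{ThmMainTame}
Let $q>[K:k(t)]$ be a power of $p$. Let $\Omega$ be a Galois extension of $K^{(p')}$ with pro-$p$ Galois group, possibly trivial. Then $D_q(\Omega)=0$.
\end{theorem}

In the lemmas below we fix such a $q$, and a finite Galois extension $L/K$ of degree prime to $p$. We regard $L$ as a function field in one variable over $k$.

\subsection{Two local lemmas}

\begin{lemma}\label{LemmaNotDiv}
For every place $w$ of $L$, neither $e_w(L/k(t))$ nor $f_w(L/k(t))$ is divisible by $q$.
\end{lemma}

\begin{proof}
Consider the tower $L/K/k(t)$. By Lemma \ref{LemmaEF}, each of these two numbers is the product of an integer prime to $p$ and a positive integer less than $q$.
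\end{proof}

\begin{lemma}\label{LemmaResidue}
Let $w$ be a place of $L$ with $w(t)\ge 0$, let $\lambda$ be its residue field, and let $\bar t\in\lambda$ be the residue of $t$. Then $s$ and $\bar t$ are not both $q$-th powers in $\lambda$.
\end{lemma}

\begin{proof}
The residue field of $w$ on $k(t)$ is $\kappa=k(\bar t\,)$, a finite extension of $k$. We claim that at least one of $s$ and $\bar t$ is not in $\kappa^p$. Indeed, if $\bar t\in\kappa^p$ then $\kappa=k\cdot\kappa^p$, which means that $\kappa/k$ is separable. In this case $s\notin\kappa^p$, because $s\notin k^p$.

Let $a\in\{s,\bar t\,\}$ be such that $a\notin\kappa^p$. The polynomial $X^q-a$ is irreducible over $\kappa$. If it had a root in $\lambda$, then $q$ would divide $[\lambda:\kappa]=f_w(L/k(t))$, contrary to Lemma \ref{LemmaNotDiv}.
\end{proof}

\subsection{Proof of Theorem \ref{ThmMainTame}}
By Lemma \ref{LemmaProP}, it suffices to show that $D_q(L)=0$ for every $L$ as above. Suppose that $(x,y)\in D_q(L)$ is non-zero, so that $x\ne 0$. Put $z=y^q-sx^q$. By \eqref{EqnD} we have
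\begin{equation}\label{EqnSystem}
z^q=x+tx^q,\qquad y^q=z+sx^q.
\end{equation}
Let $w$ be a place of $L$.

First assume that $w(t)\ge 0$. We claim that $w(x)\ge 0$. Dividing \eqref{EqnSystem} by $x^q$ gives
$$
\left(\frac{z}{x}\right)^q=t+x^{1-q},\qquad \left(\frac{y}{x}\right)^q=s+\frac{z}{x}\cdot x^{1-q}.
$$
If $w(x)<0$, then $w(x^{1-q})>0$. The first equation shows that $z/x$ is integral at $w$ and that its residue is a $q$-th root of $\bar t$. The second one then shows that $y/x$ is integral at $w$ and that its residue is a $q$-th root of $s$. This contradicts Lemma \ref{LemmaResidue}, and the claim is proved.

Now assume that $w(t)<0$. Then $w(t)=-e$ with $e=e_w(L/k(t))$, which is not divisible by $q$ by Lemma \ref{LemmaNotDiv}. Hence $w(z^q)\ne w(tx^q)$, and the first equation in \eqref{EqnSystem} gives
$$
w(x)=\min\{w(z^q),w(tx^q)\}\le q\cdot w(x)-e.
$$
It follows that $w(x)>0$.

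Thus the non-zero function $x$ has no poles, and it vanishes at the poles of $t$. This contradicts Lemma \ref{LemmaProduct}. \qed

\section{Non-large fields and applications}

\subsection{Proofs of the main theorems}\label{SecProofs}

\begin{proof}[Proof of Theorem \ref{ThmAbIntro}]
Let $K$ be finitely generated over $k_0$, with transcendence basis $t_1,\dots,t_n$, where $n\ge 1$. Inside an algebraic closure of $K$, let $k$ be the algebraic closure of $k_0(t_2,\dots,t_n)$ and let $F=K\cdot k$. Then $F$ is a function field in one variable over $k$.

If $K$ were contained in $F^p$, then we would have $F=K\cdot k\subseteq F^p$, which is false. So we can choose $t\in K$ with $t\notin F^p$. Let $B$ be as in \eqref{EqnB} and let $q\ge 2B+1$ be a power of $p$. Since $K^{ab}\subseteq F^{ab}$, Theorem \ref{ThmMainAb} gives $C_q(K^{ab})=0$. By Lemma \ref{LemmaNotLarge}, the field $K^{ab}$ is not large. Finally, if $K=k_0(t)$, then $F=k(t)$ and we can take $B=1$.
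\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmNilIntro}]
A finite nilpotent group is the direct product of a $p$-group and a group of order prime to $p$. Hence $\Omega=K^{nil}\cdot K^{(p')}$ is a Galois extension of $K^{(p')}$ with pro-$p$ Galois group. By Theorem \ref{ThmMainTame} we have $D_q(\Omega)=0$, so $D_q(K^{nil})=D_q(K^{(p')})=0$. We conclude by Lemma \ref{LemmaNotLarge}.
\end{proof}

\subsection{Finitely generated fields}\label{SecFG}

\begin{proof}[Proof of Corollary \ref{CoroFG}]
A finite extension $E$ of $K^{ab}$ has the form $E=K'\cdot K^{ab}$ with $K'/K$ finite, so that $K'\subseteq E\subseteq (K')^{ab}$. Theorem \ref{ThmAbIntro} gives an additive curve over $K'$ with no non-zero point over $(K')^{ab}$. Hence $E$ is not large, by Lemma \ref{LemmaNotLarge}.

If $K$ is not a global field, then it has transcendence degree $n\ge 2$ over $\F_p$. So every finite extension $K'$ of $K$ is finite over $k(t_1)$ with $k=\F_p(t_2,\dots,t_n)$ imperfect. The same argument, with Theorem \ref{ThmNilIntro} in place of Theorem \ref{ThmAbIntro}, applies to the finite extensions of $K^{nil}$.
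\end{proof}

\subsection{Fields without extensions of small degree}\label{SecSmall}

\begin{proof}[Proof of Corollary \ref{CoroSmall}]
Let $K=\F_p^{alg}(s,t)$ with $s,t$ independent variables, and let $\Omega=K^{(p')}$. This field is infinite, and it is not large by Theorem \ref{ThmNilIntro}.

An open normal subgroup of the absolute Galois group $G_K$ has index prime to $p$ if and only if it contains all the pro-$p$ subgroups of $G_K$. Therefore $G_\Omega$ is the closed subgroup of $G_K$ generated by these pro-$p$ subgroups. In particular, $G_\Omega$ has no non-trivial finite continuous quotient of order prime to $p$.

An extension of $\Omega$ of degree $d<p$ is separable, and the degree of its Galois closure divides $d!$, which is prime to $p$. Hence $d=1$. Similarly, if $n$ is prime to $p$ and $a\in\Omega^\times$, then $\Omega(a^{1/n})/\Omega$ is cyclic of degree dividing $n$, because $\Omega$ contains the $n$-th roots of unity. Hence $a$ is an $n$-th power in $\Omega$. For odd $p$, the field $\Omega$ is quadratically closed.
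\end{proof}

\subsection{Scope of the method}\label{SecScope}
We close with three remarks on the limits of the previous arguments.

First, the choice of the curve matters. The additive curve $y^p=x+tx^p$ has infinitely many points over $\F_p(t)^{ab}$. Indeed, for each $r\in\F_p(t)$ we get a point by taking $y=rx$ and $x^{p-1}=(r^p-t)^{-1}$, and the last equation defines a Kummer extension. The two exponents $q$ and $pq$ in \eqref{EqnC} prevent this, through Lemma \ref{LemmaSupport}.

Secondly, over a perfect field every additive curve is isomorphic to the affine line \cite{Russell}. Thus our results do not decide whether the perfect closure of $K^{ab}$ is large. They also leave open the maximal nilpotent extension of a global function field, and the maximal solvable extension of a function field.

Finally, no additive curve can give a counterexample to Koenigsmann's conjecture. For such a curve $U$ over an infinite field $\Omega$, the projection to the $y$-coordinate is a separable isogeny to the additive group. If $N$ is its kernel, we get an exact sequence
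$$
U(\Omega)\to\Omega\to H^1(\Omega,N).
$$
When the absolute Galois group of $\Omega$ is finitely generated, the last group is finite, and so $U(\Omega)$ is infinite.

\end{document}
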